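\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb}
\title{{\bf The Kazhdan--Lusztig correspondence at all noncritical levels}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{rema}{Remark}[section]
\newtheorem{propo}[rema]{Proposition}
\newtheorem{theo}[rema]{Theorem}
\newtheorem{defi}[rema]{Definition}
\newtheorem{lemma}[rema]{Lemma}
\numberwithin{equation}{section}

\newcommand{\pf}{\noindent{\it Proof}\hspace{2ex}}
\newcommand{\epfv}{\hspace{1em}$\square$\vspace{1em}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\St}{{\rm St}}
\newcommand{\one}{{\bf 1}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fu}{{\mathfrak u}}
\newcommand{\ff}{{\mathfrak f}}
\newcommand{\C}{{\mathbb C}}
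\newcommand{\N}{{\mathbb N}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\Ok}{{\mathcal O}_\kappa}
\newcommand{\Fk}{{\mathcal F}_\kappa}
\newcommand{\Mk}{{\mathcal M}_\kappa}
\newcommand{\Cq}{{\mathcal C}_q}
\newcommand{\Tq}{{\mathcal T}_q}

\begin{document}
\maketitle

\begin{abstract}
We determine the braided tensor category of finitely generated
grading-restricted modules for the universal affine vertex operator
algebra of any simple Lie algebra, at any noncritical level
$\kappa-h^\vee$. If $\kappa$ is not a positive rational number, it is
equivalent to the category of finite-dimensional modules for Lusztig's
quantum group, with no restriction on the type or on the order of the
root of unity. If $\kappa$ is a positive rational number, its rigid
objects are its projective objects, these form the category of quantum
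tilting modules, and they determine the whole category. As a
consequence, the modules for the simple affine vertex operator algebra
form the semisimplification of the category of tilting modules, whether
or not the level is admissible.
\end{abstract}

\section{Introduction}

Let $\fg$ be a complex simple Lie algebra with dual Coxeter number
$h^\vee$, and let $\Ok$ be the category of quotients of generalized Weyl
modules of level $\kappa-h^\vee$ for the affine Lie algebra $\hat\fg$.
For $\kappa\notin\Q_{\geq0}$, Kazhdan and Lusztig \cite{KL} gave $\Ok$ a
tensor product and compared it with the category $\Cq$ of
finite-dimensional modules for the quantum group at
$q=e^{\pi\sqrt{-1}/\kappa}$. Their equivalence is for simply laced
$\fg$, and in some types it excludes negative rational $\kappa$ with
small numerator. Lusztig \cite{L2} stated an extension to the other
types for numerators above an unspecified bound. Using the logarithmic
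tensor product theory of \cite{HLZ}, Zhang \cite{Z} proved that $\Ok$ is
a vertex tensor category for $\kappa\notin\Q_{\geq0}$, and a theorem of
Huang \cite{H} now gives such a structure for every $\kappa\neq0$. These
last two results do not say which tensor category one obtains.

At negative levels the first difficulty is rigidity. Etingof and Penneys
\cite{EP} found an approach through the growth of endomorphism algebras,
and McRae \cite{Mc} has recently extended it to show that $\Ok$ is rigid
for all $\fg$ and all $\kappa\notin\Q_{\geq0}$. The equivalence with
$\Cq$ in the non-simply-laced types still appears as a hypothesis in the
work of Liu and Wang \cite{LW}. They announce a proof at the levels
opposite to admissible ones, and mention further work in preparation.

For $\kappa\in\Q_{>0}$ the category $\Ok$ is usually not rigid. For
$\fg={\mathfrak{sl}}_2$, McRae and Yang \cite{MY} identified its rigid
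objects with its projective objects and with quantum tilting modules,
and constructed an exact tensor functor to $\Cq$. They asked whether
this extends to higher rank. Flake and Gruber \cite{FG} defined monoidal
structures at positive levels by transport from negative levels, through
the duality of Arkhipov and Soergel (see \cite{S}). For the simple
affine vertex operator algebra, Finkelberg \cite{F} compared the modules
at positive integral levels with the semisimplified tilting modules, and
Creutzig, Huang and Yang \cite{CHY} conjectured such an equivalence at
all admissible levels. This conjecture is proved in \cite{LW} in types
$A$, $D$ and $E$, and under the hypothesis above in the other types.
Semisimplicity and rigidity at all $\kappa\in\Q_{>0}$ are announced in
\cite{Mc}.

In this paper we identify $\Ok$, with its vertex-algebraic tensor
product, for every simple $\fg$ and every $\kappa\neq0$. For
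$\kappa\notin\Q_{\geq0}$ we prove that $\Ok\simeq\Cq$ as ribbon
categories, without exceptions (Theorem \ref{negative}). For
$\kappa\in\Q_{>0}$ we prove that the rigid objects of $\Ok$ are the
projective ones, that they form the ribbon category $\Tq$ of tilting
modules, that $\Ok$ is the category of finitely generated presheaves on
$\Tq$, and that there is an exact, essentially surjective braided tensor
functor $\Ok\to\Cq$ (Theorem \ref{positive}). This answers the question
of \cite{MY} for finitely generated modules. We do not decide whether
these modules always have finite length, and we do not need it. Finally,
for every $\kappa\in\Q_{>0}$ we identify the modules for the simple
affine vertex operator algebra with the semisimplification of $\Tq$
(Theorem \ref{simple}). This proves the conjecture of \cite{CHY} in all
types and extends it to nonadmissible levels.

All of these results follow from one characterization of the category of
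quantum group modules with Weyl flags (Theorem \ref{recognition}). We
apply it to the $\hat\fg$-modules with Weyl flags when
$\kappa\notin\Q_{\geq0}$, and to the opposite category when
$\kappa\in\Q_{>0}$. Two ideas in its proof are taken from earlier work.
The rigidity argument adapts the one in \cite{EP} and \cite{Mc} to exact
categories; the version in \cite{Mc} is credited there to ChatGPT, as
prompted by Gui. The construction of a fiber functor as a limit over
Cartan components is due to Kazhdan and Lusztig \cite{KL} (see also
\cite{NT}). We prove that this functor is monoidal by a filtration and a
growth estimate, and we construct all divided powers directly. The
argument takes place at a single level. It uses no deformation and no
explicit solutions of the Knizhnik--Zamolodchikov equations, and this is
why no level has to be excluded.

The paper is arranged as follows. Section 2 recalls the two categories
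to be compared. In Section 3 we define Weyl categories and prove that
their tilting objects are rigid. In Section 4 we construct the fiber
functor, and in Section 5 we show that the quantum group acts on it. In
Section 6 we obtain a Weyl category from $\Ok$ for each $\kappa\neq0$.
The main results are deduced in Section 7.

We write $\N=\{0,1,2,\dots\}$ and $\Z_+=\{1,2,\dots\}$. All categories
and functors are $\C$-linear. A tensor category is not assumed to be
abelian or rigid.

\section{The category $\Ok$ and the quantum group}

In this section we fix notation and state the results that we quote.

Normalize the invariant form on $\fg$ so that long roots have square
length $2$. Let $\alpha_i$ and $\omega_i$ be the simple roots and
fundamental weights, $\Lambda$ the weight lattice, $\Lambda_+$ the set
of dominant weights, and $\leq$ the dominance order. Put
$\lambda_i=\langle\lambda,\alpha_i^\vee\rangle$ and
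$\lambda^*=-w_0\lambda$. We call $\lambda$ {\em large} if all
$\lambda_i$ are sufficiently large. Let $L_\fg(\lambda)$ be the simple
$\fg$-module of highest weight $\lambda\in\Lambda_+$ and $\chi_\lambda$
its character. On the character ring we use the form
$\langle\chi_\lambda,\chi_\mu\rangle=\delta_{\lambda,\mu}$ and the
involution $\chi_\lambda^*=\chi_{\lambda^*}$. Fix $\kappa\neq0$ and put
\[
q^x=e^{\pi\sqrt{-1}\,x/\kappa},\qquad
q_i=q^{(\alpha_i,\alpha_i)/2},\qquad
h_\lambda=\frac{(\lambda,\lambda+2\rho)}{2\kappa}.
\]

Let $\fu=\fg\otimes t^{-1}\C[t^{-1}]$ and $\fu'=\fg\otimes t\C[t]$. A
{\em generalized Weyl module} is a $\hat\fg$-module of level
$\kappa-h^\vee$ induced from a finite-dimensional $\fg[t]$-module on
which $\fu'$ acts nilpotently. The {\em Weyl module} $M(\lambda)$ is
induced from $L_\fg(\lambda)$. It has lowest conformal weight
$h_\lambda$ and simple quotient $L(\lambda)$. The module $V=M(0)$ is the
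universal affine vertex operator algebra.

Let $\Mk$ be the category of generalized $V$-modules
$W=\coprod_nW_{[n]}$ whose generalized $L_0$-eigenspaces $W_{[n]}$ are
finite dimensional and whose weights lie in finitely many sets $n+\N$.
It is abelian and closed under the contragredient functor $W\mapsto W'$.
We take $\Ext^1$ of modules in $\Mk$. As in \cite{Z}, $\Ok$ is the
category of quotients of generalized Weyl modules. Its objects are the
finitely generated objects of $\Mk$. Since $C_1(W)=\fu W$, they are also
the $C_1$-cofinite grading-restricted generalized $V$-modules. We write
$W_\fu=W/\fu W$.

\begin{theo}\label{huang}
{\rm (\cite{Z} for $\kappa\notin\Q_{\geq0}$; \cite[Theorem 1.2]{H} in
general.)} The construction of \cite{HLZ} makes $\Ok$ a vertex tensor
category, and in particular a braided tensor category with tensor
product $\boxtimes$ and unit $V$.
\end{theo}

We recall three properties of this structure. For $W_3$ in $\Mk$, the
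space $\Hom(W_1\boxtimes W_2,W_3)$ is the space of logarithmic
intertwining operators of type $\binom{W_3}{W_1\,W_2}$; the image of
such an operator lies in $\Ok$ by \cite{Mi}. So $\boxtimes$ is right
exact, and the symmetries of intertwining operators give a natural
isomorphism
\begin{equation}\label{GV}
\Hom(W_1\boxtimes W_2,V')\cong\Hom(W_1,W_2').
\end{equation}
The braiding takes $\cY(w_1,x)w_2$ to
$e^{xL_{-1}}\cY(w_2,e^{\pi\sqrt{-1}}x)w_1$, where $\cY$ denotes the
universal intertwining operators. The operator $e^{2\pi\sqrt{-1}L_0}$ is
a twist for this braiding.

Next let $\Cq$ be the category of finite-dimensional $\Lambda$-graded
modules for Lusztig's divided power quantum group with parameters $q_i$
\cite[Chapters 31, 32]{L1}. By the triangular decomposition, such a
module is a graded space with operators $E_i^{(n)}$ and $F_i^{(n)}$ of
degrees $\pm n\alpha_i$, giving actions of $U_q^+$ and $U_q^-$, such
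that, for $x$ of weight $\mu$,
\begin{equation}\label{comm}
E_i^{(n)}F_j^{(m)}=F_j^{(m)}E_i^{(n)}\quad(i\neq j),\qquad
E_i^{(n)}F_i^{(m)}x=\sum_{k\geq0}
\genfrac{[}{]}{0pt}{}{n-m+\mu_i}{k}_{q_i}F_i^{(m-k)}E_i^{(n-k)}x.
\end{equation}
For $x$ and $x'$ of weights $\mu$ and $\mu'$, the tensor product is
given by
\begin{align}
F_i^{(n)}(x\otimes x')&=\sum_{k+l=n}q_i^{k(l-\mu'_i)}
F_i^{(k)}x\otimes F_i^{(l)}x',\label{copF}\\
E_i^{(n)}(x\otimes x')&=\sum_{k+l=n}q_i^{l(k+\mu_i)}
E_i^{(k)}x\otimes E_i^{(l)}x'.\label{copE}
\end{align}

The Weyl module $\Delta_q(\lambda)$ has character $\chi_\lambda$. It is
the universal object of $\Cq$ generated by a highest weight vector of
weight $\lambda$, and it is also generated by its lowest weight vector.
Let $L_q(\lambda)$ be its simple quotient and put
$\nabla_q(\lambda)=\Delta_q(\lambda^*)^*$. Then
$\Ext^1(\Delta_q(\lambda),\nabla_q(\mu))=0$. Let $\Cq^\Delta$ and
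$\Cq^\nabla$ be the categories of modules filtered by the
$\Delta_q(\lambda)$ and by the $\nabla_q(\lambda)$, respectively. Their
intersection $\Tq$ is the category of {\em tilting modules}, with
indecomposable objects $T_q(\lambda)$.

The category $\Cq$ is ribbon. We use the standard braiding for which
\begin{equation}\label{qbraid}
\sigma(x\otimes x')=q^{(\mu,\mu')}x'\otimes x
\quad\mbox{if }F_i^{(n)}x=0\mbox{ for all }i\mbox{ and all }n>0,
\end{equation}
and the twist that acts on $\Delta_q(\lambda)$ by
$q^{(\lambda,\lambda+2\rho)}$.

\begin{theo}\label{steinberg}
The category $\Cq$ has a simple projective object $\St$, and its
projective and injective objects coincide.
\end{theo}

For $\kappa\notin\Q$ this holds because $\Cq$ is semisimple \cite{APW}.
For roots of unity of arbitrary order it is the first theorem in the
introduction of \cite{N}, with $\St$ the Steinberg module. Since Weyl
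modules are indecomposable, $\St=\Delta_q(s)$ for some $s\in\Lambda_+$.
For any $N$, the module $N\otimes\St^*\otimes\St$ is projective and maps
onto $N$.

\section{Weyl categories and rigidity}

In this section we isolate the properties of modules with Weyl flags
that we need, and show that they force tilting objects to be rigid.

In an exact category, the two maps of a short exact sequence are called
an {\em inflation} and a {\em deflation}. We call an object $T$
{\em tilting} if $\Ext^1(X,T)=0$ for all $X$. In a tensor category we
write $B(X)=\Hom(X,\one)$.

\begin{defi}{\rm
A {\em Weyl category} is an idempotent complete exact category $\cE$
with a braided tensor structure $(\otimes,\one,\sigma)$ and objects
$\Delta(\lambda)$, $\lambda\in\Lambda_+$, such that $\Delta(0)=\one$ and
the following hold.
\begin{description}
\item[(W1)] Every object has a finite filtration with factors
$\Delta(\lambda)$. The spaces $\Hom(\Delta(\lambda),\Delta(\mu))$ and
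$\Ext^1(\Delta(\lambda),\Delta(\mu))$ are finite dimensional. They
vanish unless $\lambda<\mu$, except that $\End\Delta(\lambda)=\C$.
\item[(W2)] The tensor product is exact in each variable. There is a
function $\chi$, additive on exact sequences, with
$\chi(\Delta(\lambda))=\chi_\lambda$ and
$\chi(X\otimes Y)=\chi(X)\chi(Y)$.
\item[(W3)] For each tilting object $T$ there are a tilting object
$T^\vee$ and a morphism $\ev:T^\vee\otimes T\to\one$ inducing bijections
$\Hom(X,T^\vee)\to B(X\otimes T)$. Moreover $\chi(T^\vee)=\chi(T)^*$ and
$T^{\vee\vee}\cong T$.
\item[(W4)] For each $Y$ there is an $n$ with
$\dim\End(Y^{\otimes n})<n!$.
\item[(W5)] On
$\Hom(\Delta(\lambda+\mu),\Delta(\lambda)\otimes\Delta(\mu))$ the double
braiding acts by $q^{2(\lambda,\mu)}$. If $\lambda=\mu$, the braiding
acts by $q^{(\lambda,\lambda)}$.
\end{description}}
\end{defi}

Until the end of Section 5, $\cE$ is a Weyl category, which we may
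assume to be strict. Let $\preceq$ be the lexicographic order on
$\Lambda$ in the basis of simple roots. It is a total order that refines
$\leq$ and is compatible with addition. By (W1), each $X$ has a
functorial decreasing filtration $X^{\succeq\lambda}$ in which
$X^{\succeq\lambda}/X^{\succ\lambda}$ is a direct sum of
$\langle\chi(X),\chi_\lambda\rangle$ copies of $\Delta(\lambda)$. We say
that $X$ has {\em top} $\lambda$ if
$\chi(X)\in\chi_\lambda+\sum_{\mu<\lambda}\N\chi_\mu$. In that case
$\Hom(\Delta(\lambda),X)$ is a line whose nonzero elements are
inflations.

\begin{lemma}\label{basic}
(a) The functor $B$ is exact, $\dim B(X)=\langle\chi(X),\chi_0\rangle$,
and every nonzero element of $B(X)$ is a deflation.

(b) Every $X$ has an inflation into a tilting object. If $\lambda$ is
the $\preceq$-largest weight with $\Ext^1(\Delta(\lambda),X)\neq0$, the
cokernel can be taken to have only factors $\Delta(\mu)$ with
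$\mu\preceq\lambda$. There are tilting objects with any given top.

(c) If $T$ is tilting, then
$\dim\Hom(X,T)=\langle\chi(X),\chi(T)\rangle$. If $c:Z\to X$ is nonzero,
then $g\circ(c\otimes1)\neq0$ for some object $T_1$ and some
$g\in B(X\otimes T_1)$.
\end{lemma}
\pf By (W1), $\Ext^1(\Delta(\lambda),\one)=0$ for all $\lambda$, and
every map $X\to\one$ factors through $X/X^{\succ0}$, a sum of copies of
$\one$. This gives (a).

Part (b) is Ringel's construction \cite{R}. The universal extension
$X_1$ of copies of $\Delta(\lambda)$ by $X$ satisfies
$\Ext^1(\Delta(\mu),X_1)=0$ for $\mu\succeq\lambda$, and we repeat with
$X_1$. Each weight added is strictly below a factor of $X$ in the
dominance order, so the process stops. Applied to $\Delta(\mu)$, it
gives a tilting object with top $\mu$.

By (W3), every tilting object is of the form $T_1^\vee$. The formula in
(c) then follows from (a). For the last statement, compose $c$ with an
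inflation $X\to T_1^\vee$ and apply (W3). \epfv

The next proposition is our version of the argument of \cite{EP} and
\cite{Mc}.

\begin{propo}\label{injective}
For $T$ tilting and any $Y$ and $Z$, the following map is injective:
\[
\zeta:\Hom(Z,T\otimes Y)\to\Hom(T^\vee\otimes Z,Y),\qquad
\zeta(c)=(\ev\otimes1)(1\otimes c).
\]
\end{propo}
\pf Suppose that $c\neq0$ and $\zeta(c)=0$. Choose $T_1$ and $g$ as in
Lemma \ref{basic}(c), and replace $Y$, $Z$, $c$ by $Y\otimes T_1$,
$Z\otimes T_1$, $c\otimes1$. We may thus assume that
$g\in B(T\otimes Y)$ and $gc\neq0$. By (W3),
\begin{equation}\label{kill}
(e\otimes1_Y)(1_N\otimes c)=0\quad\mbox{for all $N$ and all }
e\in B(N\otimes T).
\end{equation}
Let $M=Y^{\otimes(n-1)}$, and for $f\in\End(Y\otimes M)$ put
\[
\tr(f)=(g\otimes1_M)(1_T\otimes f)(c\otimes1_M)\in\Hom(Z\otimes M,M).
\]
For $a,a'\in\End(M)$ we have
$\tr((1\otimes a)f(1\otimes a'))=a\,\tr(f)(1\otimes a')$. Since $gc$ is
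a deflation, so is $\tr(1)=gc\otimes1_M$. Hence $\tr(1\otimes a)=0$ only
if $a=0$.

Let $\sigma_k$ be the braiding of the $k$th and $(k+1)$st factors of
$Y^{\otimes n}$. The hexagon axiom, naturality and (\ref{kill}) give
\[
(g\otimes1_Y)(1_T\otimes\sigma_{Y,Y})(c\otimes1_Y)
=(g\sigma_{T,Y}^{-1}\otimes1_Y)(1_Y\otimes c)\sigma_{Z,Y}=0,
\]
so $\tr(\sigma_1)=0$. Put $d_j=\sigma_{j-1}\cdots\sigma_1$ for
$1\leq j\leq n$. For $i<j$ the braid relations give
\[
d_i^{-1}d_j=(\sigma_{j-1}\cdots\sigma_2)\,\sigma_1\,
(\sigma_2^{-1}\cdots\sigma_i^{-1}),
\]
so $\tr(d_i^{-1}d_j(1\otimes a))=0$ for all $a$. Suppose that
$\sum_jd_j(1\otimes a_j)=0$, and that $i$ is the least index with
$a_i\neq0$. Multiplying by $d_i^{-1}$ and applying $\tr$ gives
$\tr(1\otimes a_i)=0$, which is impossible. Therefore
$\dim\End(Y^{\otimes n})\geq n\dim\End(Y^{\otimes(n-1)})$ for all $n$,
contrary to (W4). \epfv

\begin{theo}\label{rigid}
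Tensor products of tilting objects are tilting, and $(T^\vee,\ev)$ is a
dual of each tilting object $T$.
\end{theo}
\pf Let $T$ and $Y$ be tilting and put $X=T\otimes Y$. By Proposition
\ref{injective} and Lemma \ref{basic}(c),
\begin{equation}\label{upper}
\dim\Hom(\Delta(\lambda),X)\leq
\dim\Hom(T^\vee\otimes\Delta(\lambda),Y)
=\langle\chi_\lambda,\chi(X)\rangle
\end{equation}
for all $\lambda$. If $X$ is not tilting, take $\lambda$ and an exact
sequence $0\to X\to T_1\to C\to0$ as in Lemma \ref{basic}(b). Then
$\dim\Hom(\Delta(\lambda),C)=\langle\chi_\lambda,\chi(C)\rangle$ by
(W1), and the long exact sequence gives
\[
\dim\Hom(\Delta(\lambda),X)=\langle\chi_\lambda,\chi(X)\rangle
+\dim\Ext^1(\Delta(\lambda),X).
\]
This contradicts (\ref{upper}). So $X$ is tilting, and equality holds in
(\ref{upper}).

Taking $\lambda=0$ and $Y=T^\vee$, we find $c:\one\to T\otimes T^\vee$
with $\zeta(c)=1$. This is one of the two duality identities. It implies
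that $y=1_T-(1\otimes\ev)(c\otimes1)$ satisfies
$\ev\circ(1\otimes y)=0$. For any $g\in B(T\otimes T_1)$, the morphism
$g\sigma_{T_1,T}$ factors through $\ev$ as in (W3), so
$g\circ(y\otimes1)=0$. By Lemma \ref{basic}(c), $y=0$, which is the
other identity. \epfv

\section{The fiber functor}

In this section we construct an exact tensor functor from $\cE$ to
$\Lambda$-graded vector spaces.

\begin{lemma}\label{cartan}
There are inflations
$\iota_{\lambda,\mu}:\Delta(\lambda+\mu)\to
\Delta(\lambda)\otimes\Delta(\mu)$, equal to the identity if $\lambda$
or $\mu$ is $0$, such that
\[
(\iota_{\lambda,\mu}\otimes1)\iota_{\lambda+\mu,\nu}
=(1\otimes\iota_{\mu,\nu})\iota_{\lambda,\mu+\nu},\qquad
\sigma\iota_{\lambda,\mu}=q^{(\lambda,\mu)}\iota_{\mu,\lambda}.
\]
\end{lemma}
\pf To a word ${\bf j}=(j_1,\dots,j_n)$ of weight
$\lambda=\sum_k\omega_{j_k}$ attach the line
$\Hom(\Delta(\lambda),\bigotimes_k\Delta(\omega_{j_k}))$. The morphisms
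$q^{-(\omega_j,\omega_k)}\sigma$, applied to adjacent factors, permute
these lines. By (W5) they define an action of the symmetric group, in
which the transposition of two equal adjacent letters acts trivially on
the line of that word. Such transpositions generate the stabilizer of a
weakly increasing word. So we can choose nonzero elements $u_{\bf j}$ of
these lines that are permuted by the action, with $u_\emptyset=1$.
Define $\iota_{\lambda,\mu}$ by
$(u_{\bf j}\otimes u_{\bf k})\iota_{\lambda,\mu}=u_{\bf jk}$, for words
of weights $\lambda$ and $\mu$. This is independent of the words, and
both identities follow. \epfv

Put $\Delta^-(a)=\Delta(a^*)$, and write $\iota_{a,a'}$ also for the map
$\Delta^-(a+a')\to\Delta^-(a)\otimes\Delta^-(a')$. For $a,b\in\Lambda_+$
define an exact contravariant functor
\[
S_{a,b}(X)=B(\Delta^-(a)\otimes X\otimes\Delta(b)).
\]
Let $d_\nu(X)$ be the multiplicity of the weight $\nu$ in $\chi(X)$. For
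large $b$ we have $\chi(X)\chi_b=\sum_\nu d_\nu(X)\chi_{b+\nu}$, and
hence $\dim S_{b+\nu,b}(X)=d_\nu(X)$.

Let $f\in S_{a,b}(X)$ and $g\in S_{a',b'}(Y)$. Write $A$, $A'$, $C$,
$C'$ for $\Delta^-(a)$, $\Delta^-(a')$, $\Delta(b)$, $\Delta(b')$.
Omitting tensor signs between objects, and identity morphisms beside
braidings, put
\begin{align*}
m_1&=f\circ(1_{AX}\otimes g\otimes1_C)\circ\sigma_{A',X}
\in B(AA'XYC'C),\\
m_2&=g\circ(1_{A'}\otimes f\otimes1_{YC'})\circ\sigma_{Y,C}
\in B(A'AXYCC').
\end{align*}
By naturality, $m_1=(f\otimes g)\sigma_{A'YC',C}\,\sigma_{A',X}$ and
$m_2=(f\otimes g)\sigma_{A',AXC}\,\sigma_{Y,C}$. Therefore
$m_1\sigma_{A',A}=m_2\sigma_{C',C}$. By Lemma \ref{cartan}, the
following two expressions are equal, and we use them to define
$fg\in S_{a+a',b+b'}(X\otimes Y)$:
\begin{align}
fg&=q^{(a',a-b)}\,m_1\circ(\iota_{a,a'}\otimes1_{XY}\otimes
\iota_{b',b})\label{prodI}\\
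&=q^{-(a'-b',b)}\,m_2\circ(\iota_{a',a}\otimes1_{XY}\otimes
\iota_{b,b'}).\label{prodII}
\end{align}
This product is natural in $X$ and $Y$. It is also associative. Indeed,
for $f''\in S_{a'',b''}(Z)$, formula (\ref{prodI}) gives the same
description of $(fg)f''$ and $f(gf'')$: braid $A''=\Delta^-(a'')$ past
$X\otimes Y$ and $A'$ past $X$, apply $f''$, $g$ and $f$ in turn, and
multiply by $q^{(a'+a'',a-b)+(a'',a'-b')}$.

The space $S_{a,b}(\one)$ is a line if $a=b$ and is zero otherwise. For
$e\in S_{\eta,\eta}(\one)$, formulas (\ref{prodI}) and (\ref{prodII})
give
\begin{equation}\label{central}
ef=fe=e\circ(1\otimes f\otimes1)\circ
(\iota_{\eta,a}\otimes1_X\otimes\iota_{b,\eta}).
\end{equation}

\begin{lemma}\label{nonzero}
(a) If $T$ is tilting with top $\eta$, and $j:\Delta(\eta)\to T$ and
$j':\Delta^-(\eta)\to T^\vee$ are nonzero, then
$\ev\circ(j'\otimes j)\neq0$.

(b) There are nonzero elements $e_\eta\in S_{\eta,\eta}(\one)$ with
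$e_0=1$ and $e_\eta e_{\eta'}=e_{\eta+\eta'}$.
\end{lemma}
\pf We have $\ev\circ(j'\otimes1)\neq0$ by (W3), and
$B(\Delta^-(\eta)\otimes{\rm coker}\,j)=0$ by Lemma \ref{basic}(a). This
proves (a). Let $T_1$ and $T_2$ be tilting with tops $\eta_1$ and
$\eta_2$. By Theorem \ref{rigid}, $T_1\otimes T_2$ is tilting with top
$\eta_1+\eta_2$, and its dual is $T_2^\vee\otimes T_1^\vee$ with the
nested evaluation. By (a) and (\ref{central}), the product of nonzero
elements of $S_{\eta_2,\eta_2}(\one)$ and $S_{\eta_1,\eta_1}(\one)$ is
nonzero. Now choose nonzero $e_{\omega_i}$ and let $e_\eta$ be the
monomials in them. \epfv

Using multiplication by the $e_\eta$ as transition maps, define
\[
G_\nu(X)=\varinjlim_b S_{b+\nu,b}(X),\qquad
G(X)=\bigoplus_{\nu\in\Lambda}G_\nu(X),
\]
and write $[f]$ for the class of $f$. The functor $G$ is exact,
$G(\one)=\C$, and $\dim G_\nu(X)\leq d_\nu(X)$. By (\ref{central}), the
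product induces natural, associative and unital graded maps
$J:G(X)\otimes G(Y)\to G(X\otimes Y)$.

\begin{propo}\label{monoidal}
The maps $J$ are isomorphisms.
\end{propo}
\pf For large $b$, filter $M_b=Y\otimes\Delta(b)$ by the subobjects
$M_b^{\succeq b+\nu}$, where $\nu$ runs over the weights of $\chi(Y)$.
Write the factors as $H_{b,\nu}\otimes\Delta(b+\nu)$, with vector spaces
$H_{b,\nu}$. The morphism
$1\otimes\iota_{b,\eta}:M_{b+\eta}\to M_b\otimes\Delta(\eta)$ takes
$M_{b+\eta}^{\succeq b+\eta+\nu}$ into
$M_b^{\succeq b+\nu}\otimes\Delta(\eta)$, because the quotient by the
latter has only factors $\prec b+\eta+\nu$. On the factors it therefore
induces maps $\tau\otimes\iota_{b+\nu,\eta}$, for some linear maps
$\tau:H_{b+\eta,\nu}\to H_{b,\nu}$.

It follows that
$S_{a,b}(X\otimes Y)=B(\Delta^-(a)\otimes X\otimes M_b)$ has a
filtration with factors $S_{a,b+\nu}(X)\otimes H_{b,\nu}^*$, and that
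$e_\eta$ acts on these factors by $e_\eta\otimes\tau^*$. Passing to the
limit, we get a finite filtration of $G(X\otimes Y)$ with factors
$G(X)\otimes H_\nu$, where $H_\nu=\varinjlim_bH_{b,\nu}^*$.

Taking $X=\one$ shows that every $g\in S_{b'+\nu,b'}(Y)$ vanishes on
$\Delta^-(b'+\nu)\otimes M_{b'}^{\succ b'+\nu}$, and has a leading term
$e_{b'+\nu}\otimes\phi$ with $\phi\in H_{b',\nu}^*$. The map
$g\mapsto\phi$ identifies $G_\nu(Y)$ with $H_\nu$. For
$f\in S_{a,b}(X)$, formula (\ref{prodI}) now shows that $fg$ lies in the
step $\nu$ of the filtration, with leading term
$fe_{b'+\nu}\otimes\tau^*\phi$. So $J$ induces the identity map of
$G(X)\otimes H_\nu$ on each factor. \epfv

Put $\Phi(X)_\nu=G_\nu(X)^*$ and $\Phi(X)=\bigoplus_\nu\Phi(X)_\nu$.
Then $\Phi$ is an exact tensor functor to finite-dimensional
$\Lambda$-graded vector spaces. We write $f$ for $\Phi(f)$ when $f$ is a
morphism.

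\begin{propo}\label{fiber}
We have $\ch\Phi(X)=\chi(X)$. There are nonzero vectors
$v_b\in\Phi(\Delta(b))_b$ and $\bar v_a\in\Phi(\Delta^-(a))_{-a}$ with
the following properties, where $x\in\Phi(X)_\nu$.

(a) $\iota_{b,b'}v_{b+b'}=v_b\otimes v_{b'}$ and
$\iota_{a,a'}\bar v_{a+a'}=\bar v_a\otimes\bar v_{a'}$.

(b) $[f](x)=f(\bar v_a\otimes x\otimes v_b)$ for $f\in S_{a,b}(X)$.

(c) $\sigma(\bar v_a\otimes x)=q^{-(a,\nu)}x\otimes\bar v_a$.

(d) If $X$ is tilting, then $x=u(\bar v_a\otimes v_b)$ for some $a$, $b$
and some $u:\Delta^-(a)\otimes\Delta(b)\to X$.
\end{propo}
\pf Precomposition with $\iota_{b,b'}$ and with $\iota_{a',a}$ gives
maps
\[
\pi:S_{a',b'}(X\otimes\Delta(b))\to S_{a',b+b'}(X),\qquad
\bar\pi:S_{a',b'}(\Delta^-(a)\otimes X)\to S_{a'+a,b'}(X).
\]
From (\ref{prodI}) and (\ref{prodII}), respectively, we get
$\pi(fg)=f\pi(g)$ and $\bar\pi(gf)=\bar\pi(g)f$. In particular these
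maps pass to $G$. For $X=\one$ they are linear forms on $G(\Delta(b))$
and $G(\Delta^-(a))$, which we call $v_b$ and $\bar v_a$. They are
nonzero, since they take the value $1$ on the classes of
$e_b\in S_{b,0}(\Delta(b))$ and $e_a\in S_{0,a}(\Delta^-(a))$. For
general $X$, the transposes of $\pi$ and $\bar\pi$ are
$x\mapsto x\otimes v_b$ and $x\mapsto\bar v_a\otimes x$.

Part (a) follows from Lemma \ref{cartan}. For (b), regard $f$ as an
element of $S_{0,0}(\Delta^-(a)\otimes X\otimes\Delta(b))$. Its class is
the linear form $\Phi(f)$, and $\bar\pi\pi$ sends this class to
$[f]\in G(X)$. For (c), let $f\in S_{b'+\nu,b'}(X)$ and
$g\in S_{a'',b''}(\Delta^-(a))$. In (\ref{prodI}), the braidings of
$\Delta^-(a'')$ and $\Delta^-(a)$ past $X$ combine into the braiding of
$\Delta^-(a''+a)$ past $X$. Thus
\[
\bar\pi\big(fg\circ\sigma_{\Delta^-(a),X}\big)
=q^{(a'',\nu)-(a''+a,\nu)}f\,\bar\pi(g),
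\]
and (c) is the transpose of this identity.

For (d), the linear form $\ev(\,\cdot\otimes x)$ on $\Phi(X^\vee)$ is
$[f]$ for some $f\in S_{a,b}(X^\vee)$. By Theorem \ref{rigid},
$f\circ(\sigma_{\Delta^-(a),X^\vee}^{-1}\otimes1)=\ev\circ(1\otimes u)$
for some $u$, and $\ev$ is a perfect pairing of $\Phi(X^\vee)$ with
$\Phi(X)$. By (b) and (c), $u(\bar v_a\otimes v_b)$ is a nonzero scalar
times $x$, and we rescale $u$.

It remains to compute the character. Let $d=\sum_\nu d_\nu(X)$. By
Weyl's dimension formula, the irreducible constituents of $\chi(X)^n$
have dimension at most $p(n)$, for a polynomial $p$. So $X^{\otimes n}$
has at least $d^n/p(n)$ factors $\Delta(b)$. Since $\Phi$ is exact and
$\Phi(\Delta(b))\neq0$,
\[
(\dim\Phi(X))^n=\dim\Phi(X^{\otimes n})\geq d^n/p(n).
\]
Letting $n\to\infty$ gives $\dim\Phi(X)\geq d$. Hence all the
inequalities $\dim\Phi(X)_\nu\leq d_\nu(X)$ are equalities. \epfv

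\begin{rema}\label{mirror}{\rm
Reverse the order of the tensor product, replace $\sigma_{X,Y}$ by
$\sigma_{Y,X}$, and exchange $\Delta(\lambda)$ with $\Delta^-(\lambda)$.
The result is again a Weyl category. This operation exchanges $S_{a,b}$
with $S_{b,a}$, and (\ref{prodI}) with (\ref{prodII}). So it leads to
the same functor $\Phi$ with the opposite grading, and exchanges $v_b$
with $\bar v_b$. It also exchanges (\ref{copF}) with (\ref{copE}). We
call it {\em mirror symmetry}.}
\end{rema}

\section{The action of the quantum group}

In this section we make $\Phi$ a functor to $\Cq$ and prove that it is
an equivalence onto $\Cq^\Delta$. We begin with the vectors that play
the role of $F_i^{(n)}v_b$.

\begin{lemma}\label{string}
Fix $i$. There are vectors $y_{b,n}$ spanning
$\Phi(\Delta(b))_{b-n\alpha_i}$, for $n\in\N$, such that $y_{b,0}=v_b$
and
\begin{equation}\label{ycop}
\iota_{b,b'}\,y_{b+b',n}=\sum_{k+l=n}q_i^{k(l-b'_i)}
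y_{b,k}\otimes y_{b',l}.
\end{equation}
\end{lemma}
\pf The transposes of the maps $\iota$ make
$R=\bigoplus_b\Phi(\Delta(b))^*$ an associative algebra. It is generated
by the spaces $\Phi(\Delta(\omega_j))^*$, because each $\iota$ is an
inflation. The form $v_b^*=e_b(\bar v_b\otimes\cdot\,)$ is dual to
$v_b$, and $v_b^*v_{b'}^*=v_{b+b'}^*$. Evaluate the identity
\[
e_b\otimes1_X=(1_X\otimes e_b)(\sigma_{\Delta^-(b),X}\otimes1)
(1\otimes\sigma_{\Delta(b),X})
\]
on $\bar v_b\otimes y\otimes x$, with $x$ of weight $\nu$. Proposition
\ref{fiber}(c) gives
$(1\otimes v_b^*)\sigma(y\otimes x)=q^{(b,\nu)}v_b^*(y)x$. If
$\phi\in\Phi(\Delta(b'))^*$ is supported in weight $b'-\beta$, it
follows that
\[
\phi v_b^*=q^{-(b,b')}(\phi\otimes v_b^*)\,\sigma\iota_{b,b'}
=q^{-(b,\beta)}v_b^*\phi.
\]

Let $z$ be a nonzero form supported on the line
$\Phi(\Delta(\omega_i))_{\omega_i-\alpha_i}$. Then
$zv_b^*=q_i^{-b_i}v_b^*z$. The only weights of the form
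$\omega_j-n\alpha_i$ in $\chi_{\omega_j}$ are $\omega_j$ and, for $j=i$,
$\omega_i-\alpha_i$. Therefore, for $0\leq n\leq b_i$, the element
$z_{b,n}=v_{b-n\omega_i}^*z^n$ spans the dual of the line
$\Phi(\Delta(b))_{b-n\alpha_i}$. Moreover
$z_{b,k}z_{b',l}=q_i^{k(l-b'_i)}z_{b+b',k+l}$. Let $y_{b,n}$ be dual to
$z_{b,n}$ for $n\leq b_i$, and let $y_{b,n}=0$ for $n>b_i$. \epfv

By Lemma \ref{basic}(b) and Proposition \ref{fiber}(d), we have the
following criterion.
\begin{equation}\label{criterion}
\mbox{A linear operator on $\Phi(X)$, natural in $X$, is zero if it
kills every $\bar v_a\otimes v_b$.}
\end{equation}

\begin{propo}\label{operators}
There are operators $E_i^{(n)}$ and $F_i^{(n)}$ on $\Phi(X)$, of degrees
$\pm n\alpha_i$, natural in $X$ and equal to $1$ for $n=0$, that satisfy
(\ref{comm}), (\ref{copF}) and (\ref{copE}).
\end{propo}
\pf Define $F_i^{(n)}x$, as a linear form on $G(X)$, by
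\begin{equation}\label{defF}
[f](F_i^{(n)}x)=(-1)^nq_i^{n(b_i-n+1)}
f(\bar v_a\otimes x\otimes y_{b,n}),\qquad f\in S_{a,b}(X).
\end{equation}
By (\ref{central}) and (\ref{ycop}), replacing $f$ by $e_\eta f$
multiplies the last factor by $q_i^{-n\eta_i}$. So (\ref{defF}) depends
only on $[f]$. The operator is natural, and $F_i^{(0)}=1$ by Proposition
\ref{fiber}(b).

Let $g\in S_{a',b'}(Y)$, and let $x\in\Phi(X)$ and $x'\in\Phi(Y)$ have
weights $\mu$ and $\mu'$. By (\ref{prodI}), (\ref{ycop}) and Proposition
\ref{fiber},
\begin{multline*}
(fg)(\bar v_{a+a'}\otimes x\otimes x'\otimes y_{b'+b,n})\\
=q^{(a',a-b-\mu)}\sum_{k+l=n}q_i^{l(k-b_i)}
f(\bar v_a\otimes x\otimes y_{b,k})\,
g(\bar v_{a'}\otimes x'\otimes y_{b',l}).
\end{multline*}
In a nonzero term, $\mu=a-b+k\alpha_i$ and $a'=\mu'+b'-l\alpha_i$, so
the factor in front is $q_i^{-k(\mu'_i+b'_i-2l)}$. Hence the coefficient
of $F_i^{(k)}x\otimes F_i^{(l)}x'$ in $F_i^{(n)}(x\otimes x')$ is $q_i$
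to the power
\[
n(b_i+b'_i-n+1)-k(b_i-k+1)-l(b'_i-l+1)-k(\mu'_i+b'_i-2l)+l(k-b_i).
\]
This exponent equals $k(l-\mu'_i)$, which proves (\ref{copF}). Mirror
symmetry gives operators $E_i^{(n)}$ satisfying (\ref{copE}). We are
still free to multiply $E_i^{(n)}$ by $c^n$, with $c\neq0$.

Write $E$, $F$, $e$, $v$, $\bar v$, $y$ for $E_i^{(1)}$, $F_i^{(1)}$,
$e_{\omega_i}$, $v_{\omega_i}$, $\bar v_{\omega_i}$, $y_{\omega_i,1}$,
and let $\bar y$ be the mirror image of $y$. Let $T$ be tilting with top
$\omega_i$. The weight $\omega_i-\alpha_i$ is conjugate to $\omega_i$
under the Weyl group, so it has multiplicity one in $\chi(T)$. Thus the
images of $y$ and $\bar y$ span opposite weight spaces of $\Phi(T)$ and
$\Phi(T^\vee)$, and these are perfectly paired by $\ev$. By Lemma
\ref{nonzero}(a), $e(\bar y\otimes y)\neq0$. Taking
$f=e\in S_{0,\omega_i}(\Delta^-(\omega_i))$ in (\ref{defF}) gives
$F\bar y\neq0$, and by symmetry $Ey\neq0$.

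By naturality, $e$ vanishes on the images of $E$ and $F$. From
\[
0=e(F(\bar y\otimes v))=q_i^{-1}e(F\bar y\otimes v)+e(\bar y\otimes Fv)
\]
we get $Fv\neq0$. So $EFv$ is a nonzero multiple of $v$, and we rescale
so that $EFv=v$. The identities
\begin{align*}
0&=e(E(\bar v\otimes Fv))=e(E\bar v\otimes Fv)
+q_i^{-1}e(\bar v\otimes v),\\
0&=e(F(E\bar v\otimes v))=e(E\bar v\otimes Fv)
+q_i^{-1}e(FE\bar v\otimes v)
\end{align*}
then give $FE\bar v=\bar v$.

Under the operators $E_i^{(n)}$ and $F_i^{(n)}$, the spans of $v,y$ and
of $\bar v,\bar y$ are therefore standard two-dimensional modules for
quantum ${\mathfrak{sl}}_2$ at $q_i$. For $j\neq i$, the vectors
$v_{\omega_j}$ and $\bar v_{\omega_j}$ span trivial modules, by weights.
The maps $\iota$ embed $\bar v_a\otimes v_b$ in a tensor product of such
modules. So the second relation in (\ref{comm}) holds on
$\bar v_a\otimes v_b$, and hence everywhere by (\ref{criterion}).

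Finally let $i\neq j$. For $k>0$, the vectors $E_i^{(k)}F_j^{(m)}v_b$
and $F_j^{(k)}E_i^{(n)}\bar v_a$ vanish by weights. So both sides of the
first relation in (\ref{comm}) send $\bar v_a\otimes v_b$ to
$E_i^{(n)}\bar v_a\otimes F_j^{(m)}v_b$, and (\ref{criterion}) applies
again. \epfv

\begin{propo}\label{serre}
These operators make $\Phi$ an exact tensor functor $\cE\to\Cq$.
\end{propo}
\pf We show that the $F_i^{(n)}$ satisfy the relations of $U_q^-$; the
argument for $U_q^+$ is the mirror image. Let
$\ff=\bigoplus_\beta\ff_\beta$ be the free algebra on the symbols
$F_i^{(n)}$, $n>0$, of degree $n\alpha_i$. Let $I$ be the ideal
annihilating all $\Phi(X)$, and let $I_q$ be the ideal annihilating all
objects of $\Cq$. Then $\ff/I_q=U_q^-$, and $\dim\ff_\beta/I_{q,\beta}$
is the Kostant partition number $K(\beta)$.

For $u\in\ff_\beta$ we have
$u(\bar v_a\otimes v_b)=\bar v_a\otimes uv_b$. By (\ref{criterion}),
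$u\in I$ if and only if $uv_b=0$ for all $b$. The component of
$u(v_{b'}\otimes v_b)$ along $v_{b'}$ is $v_{b'}\otimes uv_b$, so the
annihilator of $v_b$ in $\ff_\beta$ decreases as $b$ increases. As
$\ff_\beta$ is finite dimensional, this annihilator is $I_\beta$ for
large $b$. Thus
\[
\dim\ff_\beta/I_\beta\leq\dim\Phi(\Delta(b))_{b-\beta}\leq K(\beta).
\]

It now suffices to prove $I\subseteq I_q$. Let $w$ be a highest weight
vector of $L_q(b)$, and let $u\in\ff_\beta$. A monomial of degree
$\beta$ in the $E_i^{(n)}$ sends $uv_b$ and $uw$ to the same multiple of
$v_b$ and $w$, because this multiple can be computed from (\ref{comm})
alone. Since $L_q(b)$ is simple, $uv_b=0$ implies $uw=0$. So $L_q(b)$ is
a graded $\ff$-module subquotient of $\Phi(\Delta(b))$. By (\ref{copF}),
any tensor product of simple objects of $\Cq$ is then a subquotient of
some $\Phi(X)$, and is annihilated by $I$. By Theorem \ref{steinberg},
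every object of $\Cq$ is a quotient of a direct sum of modules
$L_q(b)\otimes\St^*\otimes\St$. Hence $I\subseteq I_q$. \epfv

\begin{theo}\label{recognition}
For any Weyl category $\cE$, the functor $\Phi$ is an equivalence
$\cE\to\Cq^\Delta$ of exact categories and of braided tensor categories.
It takes $\Delta(\lambda)$ to $\Delta_q(\lambda)$ and identifies the
tilting objects with $\Tq$. If $\cE$ has a twist acting on
$\Delta(\lambda)$ by $q^{(\lambda,\lambda+2\rho)}$, then $\Phi$
preserves twists.
\end{theo}
\pf We first show that $B(X)\to\Hom(\Phi(X),\C)$ is bijective. It is
injective because nonzero elements of $B(X)$ are deflations. For $N$ in
$\Cq$ we have
\[
\dim\Hom(N\otimes\St,\C)=\dim\Hom(N,\St^*)
=\langle\ch N,\chi_{s^*}\rangle.
\]
Indeed, both sides are additive in $N$, since $\St^*$ is injective, and
they agree on Weyl modules. Also $\Phi(\Delta(s))\cong\St$, as the two
have the same character. By Lemma \ref{basic}(a), our map is therefore
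bijective for objects of the form $Y\otimes\Delta(s)$. For general $X$,
use the exact sequence
\[
0\to K\to X\otimes\Delta^-(s)\otimes\Delta(s)
\xrightarrow{1\otimes e_s}X\to0.
\]
A map $\Phi(X)\to\C$ pulls back to the image of a morphism from the
middle term to $\one$. This morphism vanishes on $K$ by injectivity, so
it descends to $X$.

By Theorem \ref{rigid}, $\Phi$ is now bijective on $\Hom(X,T)$ for all
tilting $T$. Every object is the kernel of a map between tilting
objects, by two applications of Lemma \ref{basic}(b), and $\Phi$
preserves this kernel. So $\Phi$ is fully faithful.

We prove that $\Phi(\Delta(\lambda))\cong\Delta_q(\lambda)$ by induction
on $\langle\lambda,\rho^\vee\rangle$. For $\mu<\lambda$, the induction
hypothesis for $\mu^*$ gives
\[
\Hom(\Phi(\Delta(\lambda)),\nabla_q(\mu))
\cong B(\Delta(\lambda)\otimes\Delta(\mu^*))=0.
\]
So no $L_q(\mu)$ with $\mu<\lambda$ is a quotient of
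$\Phi(\Delta(\lambda))$, and this module is generated by $v_\lambda$. It
is thus a quotient of $\Delta_q(\lambda)$, and it has the same
character.

If $T$ is tilting, then $\Phi(T)$ and its dual $\Phi(T^\vee)$ lie in
$\Cq^\Delta$, so $\Phi(T)$ is a tilting module. Given an exact sequence
$0\to Y\to T\to C\to0$, both $\Ext^1(X,Y)$ and
$\Ext^1(\Phi(X),\Phi(Y))$ are therefore the cokernel of
$\Hom(X,T)\to\Hom(X,C)$. Hence $\Phi$ is bijective on $\Ext^1$. It
follows that $\Phi$ is an equivalence of exact categories onto
$\Cq^\Delta$, and that it matches the tilting objects with $\Tq$.

By Proposition \ref{fiber}(c) and (\ref{qbraid}), the two braidings on
$\Phi(\Delta^-(a))\otimes\Phi(X)$ agree on $\bar v_a\otimes\Phi(X)$.
This subspace generates the module, so they agree everywhere. By the
hexagon axiom they agree when the first object is
$\Delta^-(a)\otimes\Delta(b)$. By Proposition \ref{fiber}(d) they agree
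when it is tilting, and by Lemma \ref{basic}(b) they agree in general.
Finally, the ratio of the two twists is a tensor automorphism of the
identity functor. It is trivial on each $\Delta(\lambda)$, hence on each
$\Delta^-(a)\otimes\Delta(b)$, and so it is trivial by
(\ref{criterion}). \epfv

\section{Modules with Weyl flags for $\hat\fg$}

In this section we construct a Weyl category for each $\kappa\neq0$. Let
$\Fk\subseteq\Ok$ consist of the modules having a finite filtration by
Weyl modules. It contains the generalized Weyl modules. For $W$ in $\Fk$
put $\chi(W)=\ch W_\fu$; this records the multiplicities of the
$M(\lambda)$ in $W$. The first two lemmas are standard (cf.\ \cite{KL},
\cite{S}), and we include proofs that cover both signs of $\kappa$.
Frobenius reciprocity gives, for $W$ in $\Mk$,
\begin{gather}
\Hom(W,M(\lambda^*)')=\Hom_\fg(W_\fu,L_\fg(\lambda)),\label{frob}\\
\Ext^1(M(\lambda),W)=0\quad\mbox{if $W$ has no weight in }
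h_\lambda-\Z_+.\label{extzero}
\end{gather}

\begin{lemma}\label{flags}
For $W$ in $\Ok$ the following are equivalent: (i) $W$ is in $\Fk$; (ii)
$W$ is free over $U(\fu)$; (iii) $\Ext^1(W,M(\mu)')=0$ for all $\mu$.
The category $\Fk$ is closed under extensions, direct summands and
kernels of surjections.
\end{lemma}
\pf An extension of $M(\lambda)$ by $M(\mu)'$ splits, by (\ref{extzero})
applied to it or to its contragredient. So (i) implies (iii). Assume
(iii), and write $W=W_1/K$ with $W_1$ a generalized Weyl module. By
(\ref{frob}), $K_\fu\to(W_1)_\fu$ is injective. So $H_1(\fu,W)=0$, and
the graded Nakayama lemma gives (ii). If (ii) holds and $W\neq0$, a
simple $\fg$-submodule of a lowest weight space generates a Weyl module
with free quotient, and (i) follows by induction on the rank. The last
statement follows from (ii), since finitely generated graded projective
$U(\fu)$-modules are free. \epfv

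\begin{lemma}\label{order}
Suppose that $\lambda\neq\mu$ and $L(\lambda)$ is a subquotient of
$M(\mu)$, or that $\Ext^1(M(\lambda),M(\mu))\neq0$. Then $\lambda<\mu$
if $\kappa\notin\Q_{>0}$, and $\lambda>\mu$ if $\kappa\in\Q_{>0}$. These
$\Ext^1$ spaces are finite dimensional.
\end{lemma}
\pf In the first case $h_\lambda-h_\mu\in\Z_+$, so $\kappa\in\Q$. By the
Kac--Kazhdan theorem \cite{KK}, $\lambda+\rho$ is obtained from
$\mu+\rho$ by steps $x\mapsto x'=x-m\alpha$, where $\alpha$ is a root of
$\fg$ and
\[
m=\langle x,\alpha^\vee\rangle+2n\kappa/(\alpha,\alpha)\in\Z_+
\quad\mbox{for some }n\in\N.
\]
If $\kappa<0$, then $m\leq\langle x,\alpha^\vee\rangle$, so $x'$ lies on
the segment from $x$ to $s_\alpha x$. If $\kappa>0$, then
$m\leq-\langle x',\alpha^\vee\rangle$, so $x$ lies on the segment from
$x'$ to $s_\alpha x'$. The convex hulls of the Weyl group orbits thus
decrease in the first case and increase in the second. This gives the
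inequalities.

For the second case, $M(\mu)$ has a finite filtration whose factors are
simple or have no weight in $h_\lambda-\Z_+$. By (\ref{extzero}), only
the simple factors $L(\nu)$ contribute. By Lemma \ref{flags},
$\Ext^1(M(\lambda),L(\nu))$ is a quotient of the finite-dimensional
space $\Hom(M(\lambda),M(\nu^*)'/L(\nu))$. If this space is nonzero,
then $\lambda\neq\nu$ and $L(\lambda^*)$ is a subquotient of $M(\nu^*)$.
Now apply the first case twice. \epfv

The next proof uses the double dual construction of \cite{KL}.

\begin{propo}\label{tensor}
The category $\Fk$ is closed under $\boxtimes$. On $\Fk$ the tensor
product is exact in each variable, and
$\chi(W_1\boxtimes W_2)=\chi(W_1)\chi(W_2)$.
\end{propo}
\pf First let $W_1$ be a generalized Weyl module, induced from $N$. Let
$N^1$ be $N$ with $a\otimes f(t)$ acting as $a\otimes f(1+t)$. This is a
$\hat\fg$-module of level $0$. Put $Z=N^1\otimes W_2$, and give the full
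dual $Z^*$ the contragredient action.

For $X$ in $\Mk$, intertwining operators of type $\binom{X}{W_1\,W_2}$
correspond to $P(1)$-intertwining maps \cite{HLZ}. The Jacobi identity
for such a map need only be checked on the generators of $V$
(\cite[Theorem 9.3.3]{FB}; cf.\ \cite[Section 4]{Z}). So these maps are
the forms on $X'\otimes W_1\otimes W_2$ invariant under
$\fg[t^{\pm1},(t-1)^{-1}]$. Since $W_1$ is induced, restriction
identifies them with the $\fg[t^{\pm1}]$-invariant forms on
$X'\otimes N^1\otimes W_2$, that is, with the $\hat\fg$-module maps
$X'\to Z^*$.

Let $\Sigma_n\subseteq Z^*$ be the subspace killed by the elements of
$U(\fu')$ of degree greater than $n$. By the
Poincar\'e--Birkhoff--Witt theorem, $\Sigma=\bigcup_n\Sigma_n$ is a
restricted $\hat\fg$-submodule. It contains the image of every map
$X'\to Z^*$. The module $Z$ is free over $U(\fu)$, with
$Z_\fu\cong N\otimes(W_2)_\fu$ as a $\fg$-module. Hence
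\[
\Sigma_0=(Z_\fu)^*,\qquad
\Sigma_n/\Sigma_{n-1}\cong\Hom_\C(U(\fu')_n,\Sigma_0).
\]
The operator $L_0$ preserves $\Sigma_n$ and acts on this quotient as
$n+L_0|_{\Sigma_0}$. So $\Sigma$ lies in $\Mk$ and has the graded
dimension of $U(\fu)\otimes\Sigma_0$. Since $(\Sigma')_\fu=\Sigma_0^*$,
the module $\Sigma'$ is finitely generated and free over $U(\fu)$.
Moreover $\Hom(X',Z^*)=\Hom(\Sigma',X)$. Therefore
$W_1\boxtimes W_2=\Sigma'$ lies in $\Fk$, and $\chi$ is multiplicative
in this case. As $\chi$ determines the graded dimension, the right exact
functor $W_1\boxtimes-$ is exact on $\Fk$.

Now let $W$ be any object of $\Fk$, and let
$0\to X_1\to X_2\to X_3\to0$ be exact in $\Fk$. We must show that
$W\boxtimes X_1\to W\boxtimes X_2$ is injective. By induction on a Weyl
flag, we may assume that $X_3$ is a Weyl module. Write $W=W_1/K$, with
$W_1$ a generalized Weyl module and $K$ in $\Fk$. By the first case,
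both $W_1\boxtimes X_1\to W_1\boxtimes X_2$ and
$K\boxtimes X_3\to W_1\boxtimes X_3$ are injective. The snake lemma
gives the required injectivity. The remaining statements follow by
filtering one factor by Weyl modules. \epfv

Suppose now that $\kappa\in\Q_{>0}$. Let $\widehat{\mathcal O}_\kappa$
be the abelian category of modules that are unions of submodules in
$\Ok$. All conformal weights in $\widehat{\mathcal O}_\kappa$ are
nonnegative, and $\Hom(V,W)=W_{[0]}$. In particular $V$ is projective.

\begin{lemma}\label{proj}
Let $\kappa\in\Q_{>0}$. Each $L(\lambda)$ has a projective cover
$P(\lambda)$ in $\widehat{\mathcal O}_\kappa$, and $P(\lambda)$ lies in
$\Fk$. Every object of $\Ok$ is a quotient of a finite sum of these. For
each projective $P$ in $\Ok$ there is a projective $P^\vee$ in $\Ok$
with $\Hom(P^\vee,W)\cong\Hom(P,W')^*$, naturally in $W\in\Mk$. Moreover
$P^{\vee\vee}\cong P$ and $\chi(P^\vee)=\chi(P)^*$.
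\end{lemma}
\pf The space $W_{[h_\lambda]}$ is a natural direct summand of the
subspace of $W$ killed by $U(\fu')_{>h_\lambda}$. So the exact functor
$W\mapsto\Hom_\fg(L_\fg(\lambda),W_{[h_\lambda]})$ is represented by a
direct summand $Q_\lambda$ of the generalized Weyl module induced from
$(U(\fu')/U(\fu')_{>h_\lambda})\otimes L_\fg(\lambda)$. The module
$Q_\lambda$ is projective and maps onto $L(\lambda)$, and $P(\lambda)$
is one of its indecomposable summands. Every nonzero module has a
subquotient $L(\lambda)$, so the $P(\lambda)$ generate.

For $P=Q_\lambda$ we can take $P^\vee=Q_{\lambda^*}$, and the general
case follows by passing to sums and summands. The defining property
gives $P^{\vee\vee}\cong P$. The modules $M(\mu^*)$ and $M(\mu)'$ have
the same graded character, and hence the same composition
multiplicities. By (\ref{frob}),
\[
\langle\chi(P^\vee),\chi_\mu\rangle=\dim\Hom(P,M(\mu^*))
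=\dim\Hom(P,M(\mu)')=\langle\chi(P),\chi_{\mu^*}\rangle.
\]
This proves the last statement. \epfv

For $\kappa\notin\Q_{>0}$, put $\cE_\kappa=\Fk$ and
$\Delta(\lambda)=M(\lambda)$. For $\kappa\in\Q_{>0}$, let $\cE_\kappa$
be the opposite category of $\Fk$, with $X\otimes Y=Y\boxtimes X$ and
$\Delta(\lambda)=M(\lambda^*)$, and with $\chi$ replaced by $\chi^*$. In
this case $\sigma_{X,Y}$ is the braiding $X\boxtimes Y\to Y\boxtimes X$
of $\Fk$, read backwards.

\begin{propo}\label{weylcat}
For every $\kappa\neq0$, $\cE_\kappa$ is a Weyl category.
\end{propo}
\pf Conditions (W1) and (W2) follow from Lemmas \ref{flags} and
\ref{order} and Proposition \ref{tensor}.

For (W3), first let $\kappa\notin\Q_{>0}$. By Lemma \ref{order}, Weyl
modules have finite length and $V$ is simple. So $\Ok$ is closed under
contragredients and $V'\cong V$. If $T$ is tilting, then
$\Ext^1(T',M(\mu)')=\Ext^1(M(\mu),T)=0$, so $T'$ lies in $\Fk$. It is
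tilting because $\Ext^1(M(\mu),T')=\Ext^1(T,M(\mu)')=0$. The graded
characters of Weyl modules are linearly independent, so
$\chi(T')=\chi(T)^*$. By (\ref{GV}) we can take $T^\vee=T'$.

If $\kappa\in\Q_{>0}$, the tilting objects of $\cE_\kappa$ are the
projective objects $P$ of $\Ok$, by Lemmas \ref{flags} and \ref{proj}.
By (\ref{GV}),
\[
B(X\otimes P)=(P\boxtimes X)_{[0]}\cong\Hom(P\boxtimes X,V')^*
\cong\Hom(P,X')^*\cong\Hom(P^\vee,X)
\]
naturally in $X$. The last space is $\Hom_{\cE_\kappa}(X,P^\vee)$, so
(W3) holds.

For (W4), let $d=\dim Y_\fu$. The module $Y^{\boxtimes n}$ has at most
$d^n$ factors $M(\lambda)$, each with $\dim L_\fg(\lambda)\leq d^n$ and
$|h_\lambda|=O(n^2)$. The space of maps between two of them has
dimension at most $d^n\dim U(\fu)_m$ for some $m=O(n^2)$. Since
$\log\dim U(\fu)_m=O(\sqrt m)$, the dimension of
$\End(Y^{\boxtimes n})$ grows at most exponentially.

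For (W5), we need the scalars by which certain endomorphisms of
$M(\lambda)\boxtimes M(\mu)$ act on its unique factor $M(\lambda+\mu)$.
For the double braiding, the twist gives
$e^{2\pi\sqrt{-1}(h_{\lambda+\mu}-h_\lambda-h_\mu)}=q^{2(\lambda,\mu)}$.
For $\lambda=\mu$, the scalar can be computed on the line
$\Hom(M(\lambda)\boxtimes M(\lambda),M(2\lambda^*)')$, by (\ref{frob}).
By the proof of Proposition \ref{tensor}, an intertwining operator $\cY$
of this type is determined by its matrix coefficient between highest
weight vectors,
\[
\langle w^*,\cY(w_\lambda,x)w_\lambda\rangle
=cx^{h_{2\lambda}-2h_\lambda}=cx^{(\lambda,\lambda)/\kappa}.
\]
The braiding replaces $x$ by $e^{\pi\sqrt{-1}}x$ and inserts
$e^{xL_{-1}}$, which has no effect because $L_1w^*=0$. So the scalar is
$q^{(\lambda,\lambda)}$. \epfv

\section{The equivalences}

In this section we apply Theorem \ref{recognition} to $\cE_\kappa$ and
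pass from $\Fk$ to $\Ok$. The twist $e^{2\pi\sqrt{-1}L_0}$ acts on
$M(\lambda)$ by $q^{(\lambda,\lambda+2\rho)}$, so it is preserved by
$\Phi$. Throughout, $\fg$ is an arbitrary simple Lie algebra.

\begin{theo}\label{negative}
For every $\kappa\notin\Q_{\geq0}$ there is an equivalence of ribbon
categories $\Ok\simeq\Cq$ taking $M(\lambda)$ to $\Delta_q(\lambda)$ and
$L(\lambda)$ to $L_q(\lambda)$.
\end{theo}
\pf We have the equivalence $\Phi:\Fk\to\Cq^\Delta$. Let $\mathcal P$
consist of the objects $P$ of $\Fk$ for which $\Phi(P)$ is projective.
Every projective object of $\Cq$ is a summand of a sum of modules
$\Delta_q(\lambda)\otimes\St^*\otimes\St$. So $\Phi$ identifies
$\mathcal P$ with the category of all projective objects of $\Cq$.

Each $P$ in $\mathcal P$ is projective in $\Ok$. Indeed, given a
surjection $W\to P$, choose a surjection $W_1\to W$ with $W_1$ in $\Fk$.
The composite is a deflation in $\Fk$ by Lemma \ref{flags}, so it
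splits. Each $X$ in $\Fk$ is a quotient of the object
$X\boxtimes M(s^*)\boxtimes M(s)$ of $\mathcal P$. Hence every object of
$\Ok$ is a quotient of an object of $\mathcal P$.

Thus $\Ok$ and $\Cq$ are abelian categories with enough projectives and
with equivalent categories of projectives. The equivalence extends to
$\Ok\simeq\Cq$. The extension agrees with $\Phi$ on $\Fk$, since $\Phi$
is exact there. Both tensor products are right exact, so the tensor
structure of $\Phi$ extends by projective presentations. Its
compatibility with associativity, braiding and twist holds on $\Fk$, and
passes to quotients by naturality. \epfv

A {\em presheaf} on $\Tq$ is a contravariant functor to vector spaces.
It is {\em finitely generated} if it is a quotient of a representable
one. The {\em Day convolution} of presheaves is the extension of the
tensor product of $\Tq$ that preserves colimits in each variable.

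\begin{theo}\label{positive}
Let $\kappa\in\Q_{>0}$.

(a) There is an exact braided tensor equivalence
$\Psi:\Fk\to\Cq^\nabla$, preserving twists, with
$\Psi(M(\lambda))\cong\nabla_q(\lambda)$.

(b) An object of $\Ok$ is rigid if and only if it is projective. The
functor $\Psi$ is a ribbon equivalence from the category of these
objects to $\Tq$, and $\Psi(P(\lambda))\cong T_q(\lambda)$.

(c) As a braided tensor category, $\Ok$ is equivalent to the category of
finitely generated presheaves on $\Tq$ with the Day convolution.

(d) The functor $\Psi$ extends to an exact, essentially surjective
braided tensor functor $\Ok\to\Cq$. It annihilates $L(\lambda)$ if and
only if $T_q(\lambda)$ is not projective.
\end{theo}
\pf Put $\Psi(X)=\Phi(X)^*$. Duality in $\Cq$ reverses arrows and the
order of tensor products, and it takes $\sigma_{X,Y}$ to
$\sigma_{X^*,Y^*}$. So (a) follows from Theorem \ref{recognition} and
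the definition of $\cE_\kappa$.

The projective objects of $\Ok$ are the tilting objects of $\cE_\kappa$.
They are therefore rigid, and $\Psi$ identifies them with $\Tq$. The
multiplicity of $M(\mu)$ in $P(\lambda)$ is that of $L(\lambda)$ in
$M(\mu)$. By Lemma \ref{order}, the indecomposable module
$\Psi(P(\lambda))$ has highest weight $\lambda$, so it is
$T_q(\lambda)$. Conversely, if $W$ is rigid, then
$\Hom(W,-)\cong\Hom(V,-\boxtimes W^*)$ preserves surjections. This
proves (b).

By Lemma \ref{proj}, the $P(\lambda)$ are finitely generated projective
generators of $\widehat{\mathcal O}_\kappa$. Hence
$W\mapsto\Hom(\Psi^{-1}(-),W)$ is an equivalence from
$\widehat{\mathcal O}_\kappa$ to presheaves on $\Tq$, under which $\Ok$
corresponds to the finitely generated ones. Each $W$ in $\Ok$ is the
quotient of a projective $P$ by the images of a possibly infinite family
of maps $P_j\to P$, with $P$ and the $P_j$ projective in $\Ok$. By the
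universal property of $\boxtimes$, the module $W\boxtimes W_1$ is the
quotient of $P\boxtimes W_1$ by the images of the $P_j\boxtimes W_1$.
The Day convolution has the same property. So the braided tensor
equivalence in (b) extends, which proves (c).

The projective objects of $\Cq$ lie in $\Cq^\Delta$, being summands of
sums of modules $\Phi(\Delta(\lambda)\otimes\Delta^-(s)\otimes\Delta(s))$.
They are injective, so they are tilting. Presheaves on these projective
objects are the ind-objects of $\Cq$. Restriction of presheaves is thus
an exact functor to ind-objects, which preserves colimits and sends the
presheaf represented by $T$ to $T$. By (c) it gives an exact functor
$\Ok\to\Cq$. The presentations above show that this functor extends
$\Psi$ and is a braided tensor functor. It is essentially surjective
because every object of $\Cq$ is the cokernel of a map between
projective objects. Finally, $L(\lambda)$ is annihilated exactly when
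$\Hom(P(\mu),L(\lambda))=0$ for all $\mu$ with $T_q(\mu)$ projective.
\epfv

A morphism $f$ in $\Tq$ is {\em negligible} if $fg$ has quantum trace
zero for every $g$ in the opposite direction. The quotient
$\overline{\mathcal T}_q$ of $\Tq$ by these morphisms is a semisimple
ribbon category, whose simple objects are the $T_q(\lambda)$ of nonzero
quantum dimension \cite{BW}. Let $\bar V$ be the simple quotient of $V$.

\begin{theo}\label{simple}
For every $\kappa\in\Q_{>0}$, the category of finitely generated
grading-restricted generalized $\bar V$-modules is semisimple and rigid,
and it is ribbon equivalent to $\overline{\mathcal T}_q$. The module
$L(\lambda)$ is a $\bar V$-module if and only if $T_q(\lambda)$ has
nonzero quantum dimension, and it then corresponds to $T_q(\lambda)$.
\end{theo}
\pf By right exactness, $\bar V\boxtimes W$ is the largest quotient of
$W$ that is a $\bar V$-module. So the $\bar V$-modules in $\Ok$ are
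closed under $\boxtimes$. Intertwining operators among them are the same
over $V$ and over $\bar V$. Hence the tensor product, associativity and
braiding of $\Ok$ restrict to those given by \cite{H} for $\bar V$, and
$W\mapsto\bar V\boxtimes W$ is a braided tensor functor preserving
twists.

Let $P$ and $Q$ be projective in $\Ok$. The map
\[
\Hom(P,Q)\to\Hom(P,\bar V\boxtimes Q)
=\Hom(\bar V\boxtimes P,\bar V\boxtimes Q)
\]
is surjective. A morphism $f$ lies in its kernel exactly when the
corresponding map $\hat f:P\boxtimes Q^*\to V$ has zero composite with
$V\to\bar V$, that is, when $\hat f$ is not surjective. Since $V$ is
projective and $\End V=\C$, this means that $\hat fg=0$ for all
$g:V\to P\boxtimes Q^*$. These composites are the quantum traces of the
composites of $f$ with the morphisms $Q\to P$. So the kernel consists of
the negligible morphisms, and Theorem \ref{positive}(b) gives a fully
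faithful ribbon functor from $\overline{\mathcal T}_q$ to
$\bar V$-modules.

The multiplicity of $L(\mu)$ in $\bar V\boxtimes P(\lambda)$ is the
dimension of $\Hom(P(\mu),\bar V\boxtimes P(\lambda))$, which is the
space of maps $T_q(\mu)\to T_q(\lambda)$ in $\overline{\mathcal T}_q$.
Therefore $\bar V\boxtimes P(\lambda)$ is $L(\lambda)$ if $T_q(\lambda)$
has nonzero quantum dimension, and is $0$ otherwise. By Lemma
\ref{proj}, every $\bar V$-module in $\Ok$ is a quotient of a finite sum
of the modules $\bar V\boxtimes P(\lambda)$. It is therefore semisimple
and lies in the image of our functor. \epfv

\begin{thebibliography}{APW}
\small

\bibitem[APW]{APW} H. H. Andersen, P. Polo and K. Wen, Representations
of quantum algebras, {\em Invent. Math.} {\bf 104} (1991), 1--59.

\bibitem[BW]{BW} J. W. Barrett and B. W. Westbury, Spherical categories,
{\em Adv. Math.} {\bf 143} (1999), 357--375.

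\bibitem[CHY]{CHY} T. Creutzig, Y.-Z. Huang and J. Yang, Braided tensor
categories of admissible modules for affine Lie algebras,
{\em Comm. Math. Phys.} {\bf 362} (2018), 827--854.

\bibitem[EP]{EP} P. Etingof and D. Penneys, Rigidity of non-negligible
objects of moderate growth in semisimple braided categories,
arXiv:2412.17681.

\bibitem[F]{F} M. Finkelberg, An equivalence of fusion categories,
{\em Geom. Funct. Anal.} {\bf 6} (1996), 249--267; erratum, {\bf 23}
(2013), 810--811.

\bibitem[FG]{FG} J. Flake and J. Gruber, Monoidal Ringel duality and
monoidal highest weight envelopes, arXiv:2512.19558.

\bibitem[FB]{FB} E. Frenkel and D. Ben-Zvi, {\em Vertex Algebras and
Algebraic Curves}, second edition, Amer. Math. Soc., 2004.

\bibitem[H]{H} Y.-Z. Huang, $C_1$-cofiniteness and vertex tensor
categories, arXiv:2509.20737.

\bibitem[HLZ]{HLZ} Y.-Z. Huang, J. Lepowsky and L. Zhang, Logarithmic
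tensor category theory, I--VIII; Part I is arXiv:1012.4193.

\bibitem[KK]{KK} V. Kac and D. Kazhdan, Structure of representations
with highest weight of infinite-dimensional Lie algebras,
{\em Adv. Math.} {\bf 34} (1979), 97--108.

\bibitem[KL]{KL} D. Kazhdan and G. Lusztig, Tensor structures arising
from affine Lie algebras, I--IV, {\em J. Amer. Math. Soc.} {\bf 6}
(1993), 905--947, 949--1011; {\bf 7} (1994), 335--381, 383--453.

\bibitem[LW]{LW} J. Liu and X. Wang, Knizhnik--Zamolodchikov connection
and a Kazhdan--Lusztig correspondence at admissible levels,
arXiv:2612.08440.

\bibitem[L1]{L1} G. Lusztig, {\em Introduction to Quantum Groups},
Birkh\"auser, 1993.

\bibitem[L2]{L2} G. Lusztig, Monodromic systems on affine flag
manifolds, {\em Proc. Roy. Soc. London Ser. A} {\bf 445} (1994),
231--246; errata, {\bf 450} (1995), 731--732.

\bibitem[Mc]{Mc} R. McRae, Rigidity for pivotal braided r-categories of
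moderate growth and applications to vertex operator algebras,
arXiv:2611.17732.

\bibitem[MY]{MY} R. McRae and J. Yang, The non-semisimple
Kazhdan--Lusztig category for affine ${\mathfrak{sl}}_2$ at admissible
levels, arXiv:2312.01088.

\bibitem[Mi]{Mi} M. Miyamoto, $C_1$-cofiniteness and fusion products for
vertex operator algebras, arXiv:1305.3008.

\bibitem[N]{N} C. Negron, Revisiting the Steinberg representation at
arbitrary roots of $1$, arXiv:2306.14453.

\bibitem[NT]{NT} S. Neshveyev and L. Tuset, Notes on the
Kazhdan--Lusztig theorem on equivalence of the Drinfeld category and the
category of $U_q\fg$-modules, {\em Algebr. Represent. Theory} {\bf 14}
(2011), 897--948.

\bibitem[R]{R} C. M. Ringel, The category of modules with good
filtrations over a quasi-hereditary algebra has almost split sequences,
{\em Math. Z.} {\bf 208} (1991), 209--223.

\bibitem[S]{S} W. Soergel, Character formulas for tilting modules over
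Kac--Moody algebras, {\em Represent. Theory} {\bf 2} (1998), 432--448.

\bibitem[Z]{Z} L. Zhang, Vertex tensor category structure on a category
of Kazhdan--Lusztig, {\em New York J. Math.} {\bf 14} (2008), 261--284;
arXiv:math/0701260.

\end{thebibliography}
\end{document}
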